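\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\fd}{\mathfrak d}
\newcommand{\slD}{\slashed D}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}}

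\title{The curvature and the multiplicities of the blow-up set of the Seiberg--Witten equation with multiple spinors in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
I show that the curvature of a Seiberg--Witten monopole with any number of spinors on a closed four-manifold obeys an $L^1$ bound which depends neither on the monopole nor on the $\Spinc$ structure. The blow-up set $Z$ of a degenerating sequence is $2$-rectifiable and has finite measure, and the curvatures concentrate along $Z$ with bounded integer multiplicities. For two spinors the resulting current is an integral cycle, Poincar\'e dual to the first Chern class of the determinant line bundle.
\end{abstract}

\section{Introduction}

Throughout, $X$ is a closed connected oriented Riemannian four-manifold, $E\to X$ is a Hermitian bundle of rank $n$ with a unitary connection $B$, and $\omega_0$ is an imaginary self-dual two-form, possibly zero. Choose a $\Spinc$ structure with spinor bundles $S^\pm$ and determinant line bundle $L$. The \emph{Seiberg--Witten equation with $n$ spinors} for a unitary connection $A$ on $L$, a section $\Psi$ of $\Hom(E,S^+)$, and a number $\tau>0$ is
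\begin{equation}\label{SW}
\|\Psi\|_{L^2}=1,\qquad \slD_{A\otimes B}\Psi=0,\qquad \tau^2(F_A^+-\omega_0)=\mu(\Psi).
\end{equation}
Here $\mu(\Psi)=\Psi\Psi^*-\frac12|\Psi|^2$ is viewed as a two-form by means of Clifford multiplication. The three-dimensional equation of Haydys and Walpuski \cite{HW} describes the $S^1$-invariant solutions on $M\times S^1$.

Taubes \cite{T16} proved that a sequence of solutions with $\tau_k\to0$ and a fixed $\Spinc$ structure has a subsequence along which $|\Psi_k|$ converges uniformly. Away from a closed nowhere dense set, and up to gauge transformations, this subsequence converges to a solution $(A,\Psi,0)$ of \eqref{SW}.

\begin{defn}
The \emph{blow-up set} of such a sequence is the zero locus $Z$ of $|\Psi|=\lim|\Psi_k|$. The \emph{vanishing order} $\nu(z)$ is defined by $r^{-4}\int_{B_r(z)}|\Psi|^2=r^{2\nu(z)+o(1)}$ as $r\to0$.
\end{defn}

For two spinors on a three-manifold, Haydys \cite{H} attached weights and orientations to the tangent cones of $Z$ and proved that these data determine a homology class, equal to $\PD(c_1(L))$. He conjectured that $Z$ carries an integer multiplicity rectifiable current in this class, and suggested that the curvatures converge to such a current. He also pointed to dimension four as a further direction.

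If $E$ is an $\mathrm{SU}(2)$-bundle, then $Z$ is the zero locus of a $\Z/2$ harmonic spinor. It has codimension at least two by \cite{T14}, and it is rectifiable with finite measure by Zhang \cite{Zh}. Taubes \cite[Sect.~1b]{T16} suggested that the same might hold for every $n$. The concentration of curvature has been described by holomorphic methods, by Doan \cite{D} for a surface times a circle and by Thakar \cite{Th} for K\"ahler surfaces. Degenerating sequences are not special to these geometries: on many spin four-manifolds they occur for every metric \cite{NT}.

The main result of this paper treats every metric and every number of spinors. A two-form $\alpha$ is identified with the current $\psi\mapsto\int\alpha\wedge\psi$, and $C$ denotes a constant depending only on $(X,E,B,\omega_0)$.

\begin{thm}\label{Main}
Let $(A_k,\Psi_k,\tau_k)$ be solutions of \eqref{SW}, for arbitrary $\Spinc$ structures, with $\tau_k\to0$. After passing to a subsequence and applying gauge transformations, the $\Spinc$ structure is constant, $|\Psi_k|$ converges uniformly, and $(A_k,\Psi_k)\to(A,\Psi)$ locally uniformly away from the blow-up set $Z$. Moreover:
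\begin{enumerate}[(i)]
\item $Z$ is countably $2$-rectifiable and its $t$-neighbourhood has volume at most $Ct^2$. In particular, $\cH^2(Z)\le C$.
\item $F_A$ is integrable on $X\setminus Z$, and there is an integer multiplicity rectifiable current $T=(Z,\theta,or)$ with $0\le\theta\le C$ such that
\[
\tfrac{i}{2\pi}F_{A_k}\rightharpoonup \tfrac{i}{2\pi}F_A+T\qquad\text{weakly as measures on }X.
\]
The right hand side is therefore a cycle representing $\PD(c_1(L))$ in $H_2(X;\R)$.
\item At $\cH^2$-almost every point of $Z$ the number $2\nu$ is a positive integer and $\theta\equiv2\nu \pmod 2$.
\item If $(E,B)$ has structure group $\mathrm{SU}(2)$, then $F_A=0$, $\partial T=0$, and
\[
[Z,\theta,or]=\PD(c_1(L))\quad\text{in }H_2(X;\Z).
\]
\end{enumerate}
\end{thm}

Thus the multiplicities are the ones measured by the curvature and involve no choice of gauge. Part (i) confirms Taubes' suggestion for the equation \eqref{SW}. The three-dimensional statement is the special case $X=M\times S^1$, see Corollary~\ref{Three}. Behind Theorem~\ref{Main} is an a priori estimate.

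\begin{thm}\label{Bound}
Every solution of \eqref{SW}, for every $\Spinc$ structure, satisfies
\[
\int_{B_r(x)}|F_A|\le Cr^2\qquad\text{for all }x\in X\text{ and }r>0.
\]
In particular, only finitely many $\Spinc$ structures admit a solution.
\end{thm}

No assumption on the expected dimension of the moduli space is made. Whenever $T\neq0$, which in case (iv) is forced by $c_1(L)\ne0$, neither the exponent of $r$ nor the exponent of integrability can be improved.

There are two difficulties. The first is that \eqref{SW} says nothing directly about $F_A^-$. For this reason the frequency function is not evidently monotone, and \cite{T16} proceeds without monotonicity. I show that the defect in monotonicity is a Chern--Simons term, which is controlled by the $L^{5/3}$ norm of the curvature and is summable over scales. The second is that the natural bound $|F_A|\lesssim\dist(\cdot,Z)^{-2}$ just fails to be integrable. The missing gain comes from the fact that the curvature is \emph{quadratic} in the deviation of $\Psi$ from a cone over a plane.

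Several tools are borrowed. The frequency function goes back to Almgren and was brought to gauge theory by Taubes; I use it with Kukavica's polynomial weight \cite{K}. The screening of curvature by a large spinor is used in \cite{HW,T16,P}, and \cite[Sect.~5]{T16} contains a local $L^1$ estimate for $F_A^+$. The covering method is that of Naber and Valtorta \cite{NV}, adapted to frequency functions in \cite{DMSV,Zh}. An $L^1$ estimate obtained by summing over neck regions appears in \cite{NVYM}.

\medskip
Section~\ref{SFreq} establishes monotonicity, and Section~\ref{SReg} estimates the curvature where the frequency is small. Theorem~\ref{Bound} is proved in Section~\ref{SBound} and Theorem~\ref{Main} in Section~\ref{SLimit}. The last section states what remains open.

\section{The frequency function in dimension four}\label{SFreq}

\subsection{Differential identities}

I write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ if also $b\lesssim a$. Inner products are real, $\Delta=-d^*d$ on functions, and $\gamma$ is Clifford multiplication.

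By Hodge theory $\omega_0$ is the self-dual part of a closed imaginary form $\omega_1$. Put $F=\frac i2(F_A-\omega_1)$. On $\Hom(E,S^+)$ we have $[\nabla_i,\nabla_j]=-iF_{ij}+R_{ij}$, where $R$ and its derivatives are bounded independently of $A$ and of the $\Spinc$ structure. For $\omega\in\Lambda^+$ put $c(\omega)=-i\gamma(\omega)$, and define $q(\Psi)\in\Lambda^+$ by $\la q(\Psi),\omega\ra=\la c(\omega)\Psi,\Psi\ra$. After multiplying $\Psi$ by a universal multiple of $\tau^{-1}$, the equation becomes
\begin{equation}\label{SW2}
\slD\Psi=0,\qquad F^+=q(\Psi),\qquad dF=0,
\end{equation}
and $\kappa:=\|\Psi\|_{L^2}\approx\tau^{-1}$. This normalization is used until Section~\ref{SLimit}.

With $e=|\nabla\Psi|^2+|F^+|^2$ and a bounded curvature term $\cR$, the Weitzenb\"ock formula gives
\begin{equation}\label{Weitz}
\nabla^*\nabla\Psi+c(F^+)\Psi+\cR\Psi=0,\qquad \tfrac12\Delta|\Psi|^2=e+\la\cR\Psi,\Psi\ra .
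\end{equation}
Put
\[
e'=|\nabla\Psi|^2+\tfrac14|F|^2+\tfrac12|q|^2,\qquad J(v)=\la\nabla_v\Psi,i\Psi\ra,\qquad Q(v,w)=2\la i\nabla_v\Psi,\nabla_w\Psi\ra .
\]
Solutions minimize $\int|\slD\Psi|^2+\frac12|F^+-q|^2$, which differs from $\int e'+\la\cR\Psi,\Psi\ra$ by a multiple of the constant $\int F\wedge F$. Varying the connection, and then differentiating $J$, we find
\begin{equation}\label{Max}
d^*F=4J,\qquad dJ+|\Psi|^2F=Q+O(|\Psi|^2).
\end{equation}
The Hodge Laplacian preserves $\Lambda^+$. So for both $G=F$ and $G=F^+$,
\begin{equation}\label{London0}
\nabla^*\nabla G+4|\Psi|^2G=O(|Q|+|G|+|\Psi|^2),
\end{equation}
and by Kato's inequality, in the weak sense,
\begin{equation}\label{London}
4|\Psi|^2|G|-\Delta|G|\lesssim|Q|+|G|+|\Psi|^2 .
\end{equation}

To \emph{rescale} a ball of radius $r$ to unit size is to multiply the metric by $r^{-2}$ and $\Psi$ by $r$. This preserves \eqref{SW2} and makes $R$ and $\cR$ of size $O(r^2)$. In particular, the last term of \eqref{London} becomes $r^2|\Psi|^2$.

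By \cite{Ba}, a nonzero solution of a Dirac equation on a connected manifold vanishes only on a null set. This applies to $\Psi$ and to closed anti-self-dual forms.

Fix a small $r_0>0$. For $x\in X$ and $r\le r_0$ let $\xi=\frac12\nabla d(x,\cdot)^2$ and $\varphi=(1-|\xi|^2/r^2)_+$. Define the following functions of $(x,r)$:
\begin{gather*}
H=r^{-4}\!\int\varphi^2|\Psi|^2,\qquad D=\tfrac16r^{-2}\!\int\varphi^3e,\qquad N=\frac DH,\qquad K=r\sqrt H,\\
W=\frac1{r^4H}\int\varphi^2|\nabla_\xi\Psi-N\Psi|^2,\qquad m=r^{-2/5}\|F\|_{L^{5/3}(B_r(x))},\qquad b=\frac{m^2}{K^2}.
\end{gather*}
The \emph{frequency} $N$ is invariant under rescaling, and so are $K,W,m,b$. The mean value inequality and integration of \eqref{Weitz} against a cut-off function give
\begin{equation}\label{Basic}
\sup_{B_{r/2}(x)}|\Psi|^2+r^{-2}\!\int_{B_{r/2}(x)}e\lesssim H(x,r),\qquad \sup_X|\Psi|^2+\int_Xe\lesssim\kappa^2 .
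\end{equation}

On a unit ball we can write $F=da$ with $\|a\|_{W^{1,5/3}}\lesssim\|F\|_{L^{5/3}}$, and $W^{1,5/3}\subset L^{5/2}$. Hence, if $\chi$ vanishes outside $B_r(x)$ and $r|d\chi|\lesssim1$, then
\begin{equation}\label{CS}
\Bigl|\int\chi\,F\wedge F\Bigr|=\Bigl|\int d\chi\wedge a\wedge F\Bigr|\lesssim m^2 .
\end{equation}
Since $F\wedge F=(2|F^+|^2-|F|^2)\vol$, it follows that
\begin{equation}\label{Energy}
\int_{B_{r/2}(x)}|\nabla\Psi|^2+|F|^2\lesssim(N+b)K^2 .
\end{equation}

\begin{prop}\label{Deriv}
We have
\[
r\partial_r\log H=2N+O(r^2),\qquad r\partial_rN\ge2W-C_0\bigl(r^2(1+N)+b\bigr).
\]
\end{prop}

\begin{proof}
Let $I=r^{-4}\int\varphi^2\la\Psi,\nabla_\xi\Psi\ra$. Since $r\partial_r\varphi=-\xi\varphi$ and $\operatorname{div}\xi=4+O(r^2)$, integration by parts gives $r\partial_rH=2I+O(r^2H)$. Since $\nabla\varphi^3=-6r^{-2}\varphi^2\xi$, \eqref{Weitz} gives $I=D+O(r^2H)$. This proves the first formula.

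Consider the tensor
\[
\mathsf S_{ij}=e'g_{ij}-2\la\nabla_i\Psi,\nabla_j\Psi\ra-\tfrac12F_{ik}F_{jk}.
\]
Its trace is $2e$, and $e'\vol=e\vol-\frac14F\wedge F$. Its divergence is $O(|\Psi||\nabla\Psi|)$. Indeed, the terms $F_{ik}\nabla_jF_{ik}$ cancel by $dF=0$. The term $\nabla_j\frac12|q|^2=2\la c(q)\Psi,\nabla_j\Psi\ra$ cancels by \eqref{Weitz}. The commutator contributes $-2F_{jk}J_k$, which cancels $\frac12F_{jk}(d^*F)_k$ by \eqref{Max}.

Pair $\mathsf S$ with $\nabla(\varphi^3\xi)=\varphi^3(g+O(r^2))-6r^{-2}\varphi^2\xi\otimes\xi$ and integrate. As
\[
r\partial_rD=r^{-4}\!\int\varphi^2|\xi|^2e-\tfrac13r^{-2}\!\int\varphi^3e,
\]
the result is
\begin{multline*}
r\partial_rD=r^{-4}\!\int\varphi^2\bigl(2|\nabla_\xi\Psi|^2+\tfrac12|\iota_\xi F|^2\bigr)+\tfrac14r^{-4}\!\int\varphi^2|\xi|^2F\wedge F\\
+O\Bigl(\int\varphi^3\bigl(e+|F|^2+r^{-1}|\Psi||\nabla\Psi|\bigr)\Bigr).
\end{multline*}
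By \eqref{CS} the second term is $O(r^{-2}m^2)$ and the third is $O(r^2(D+H)+m^2)$. Finally,
\[
r^{-4}\!\int\varphi^2|\nabla_\xi\Psi|^2-NI=WH+N(I-D).
\]
The second formula follows by differentiating $N=D/H$.
\end{proof}

Take $r_0$ so small that $r\partial_r\log K\in[N+\frac12,N+\frac32]$ and that, for $s\le r\le r_0$,
\begin{equation}\label{Int}
1+N(x,s)\le2\Bigl(1+N(x,r)+C_0\int_s^rb(x,t)\frac{dt}t\Bigr).
\end{equation}

\subsection{An upper bound for the Chern--Simons term}

The obvious estimate for $F^+$ in $L^2$ is of order $K$, and gives no decay of $b$. The exponent $5/3$ gains a power.

\begin{lem}\label{Plus}
$r^{-2/5}\|F^+\|_{L^{5/3}(B_r(x))}\lesssim K(x,4r)^{4/5}$ and $\|F^+\|_{L^{5/3}(X)}\lesssim\kappa^{4/5}$.
\end{lem}

\begin{proof}
Rescale to $r=1$ and put $K=K(x,4)$. By \eqref{Weitz} and Kato's inequality, $\Delta|\Psi|\ge|F^+|^2/|\Psi|-C|\Psi|$ weakly. Integrate this inequality, and also \eqref{London} with $G=F^+$, against a cut-off function on $B_2$. Using \eqref{Basic} and $|F^+|\lesssim|\Psi|^2$, we get
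\[
\int_{B_1}\frac{|F^+|^2}{|\Psi|}\lesssim K,\qquad\int_{B_1}|\Psi|^2|F^+|\lesssim K^2 .
\]
Since $|F^+|^{5/3}=(|F^+|^2/|\Psi|)^{2/3}(|\Psi|^2|F^+|)^{1/3}$, H\"older's inequality gives $\int_{B_1}|F^+|^{5/3}\lesssim K^{4/3}$. The proof on $X$ is the same.
\end{proof}

\begin{lem}\label{Minus}
Given $\vartheta,\Theta>0$ there is $C(\vartheta,\Theta)$ such that $K(x,8r)\le\Theta K(x,r)$ implies
\[
m(x,r)\le\vartheta\,m(x,2r)+C(\vartheta,\Theta)\bigl(1+K(x,r)^{4/5}\bigr).
\]
Moreover, $\|F\|_{L^{5/3}(X)}\lesssim1+\kappa^{4/5}$.
\end{lem}

\begin{proof}
Take a sequence of counterexamples, rescaled to $r=1$. We may assume that the metrics converge smoothly. The numbers $m_k=m(x_k,1)$ tend to infinity. The closed forms $G_k=F_k/m_k$ are bounded in $L^{5/3}(B_2)$, and $G_k^+\to0$ there by Lemma~\ref{Plus}.

A closed two-form satisfies $d^*G=2d^*G^+$, so its interior $L^{5/3}$ norm is bounded by $\|G^+\|_{L^{5/3}}+\|G\|_{W^{-1,5/3}}$. Hence a subsequence converges strongly in $L^{5/3}_{\rm loc}(B_2)$ to a closed anti-self-dual form $G$. It is nonzero on $B_1$, and thus nonzero almost everywhere.

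By \eqref{Basic} the functions $|\Psi_k|/K_k$ are bounded in $L^\infty\cap W^{1,2}(B_2)$. They subconverge almost everywhere to some $f\ne0$. Both $J_k/K_k^2$ and $Q_k/K_k^2$ are bounded in $L^1(B_2)$. Dividing the second equation of \eqref{Max} by $m_kK_k^2$ and passing to the limit gives $f^2G=0$, a contradiction.

The same argument with $X$ in place of both balls proves the last assertion. Only forms and functions are compared, so the $\Spinc$ structure may vary.
\end{proof}

\begin{prop}\label{Mono}
There are constants $\kappa_0,K_0,\Lambda,C_1$ with the following properties. If $\kappa\ge\kappa_0$, then $K(x,r_0/100)\gtrsim\kappa$ for all $x$, and the radius $\ell(x)$ defined by $K(x,\ell(x))=K_0$ is at most $r_0/100$. For $\ell(x)\le r\le r_0$ we have $N\le\Lambda$ and $b\lesssim K^{-2/5}$, and the function
\[
\cN:=N+C_1\bigl(r^2-K^{-2/5}\bigr)
\]
satisfies
\begin{equation}\label{Monot}
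r\partial_r\cN\ge W+r^2+K^{-2/5}.
\end{equation}
\end{prop}

\begin{proof}
The proof has two steps.

\step1{The top scales.} For $r\in[r_0/100,r_0]$ and $\kappa\ge1$ we have $D\lesssim\kappa^2$ and $m\lesssim\kappa^{4/5}$. Suppose $H(x,r_0)\ge\delta\kappa^2$ with $\delta\le1$, so that $N(x,r_0)\lesssim1/\delta$. Decrease $r$ within this interval. As long as $H\ge\delta'\kappa^2$ we have $b\lesssim\kappa^{-2/5}/\delta'$, and so $b\le1$ if $\kappa$ is large in terms of $\delta'$. Then \eqref{Int} gives $N\lesssim1/\delta$, and hence $H\ge\exp(-C/\delta)\kappa^2$. With $\delta'=\frac12\exp(-C/\delta)$, continuity shows that this bound holds down to $r_0/100$.

Now $H(x',r_0)\gtrsim H(x,r_0/100)$ whenever $d(x,x')\le r_0/2$, and $H(x,r_0)\gtrsim\kappa^2$ for some $x$. After a bounded number of repetitions we get $H(x,r_0/100)\gtrsim\kappa^2$ for all $x$, provided $\kappa$ is large. Thus $N\le\Lambda_0$ and $m\le\Lambda_0K^{4/5}$ on $[r_0/100,r_0]$, for a constant $\Lambda_0$.

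\step2{The smaller scales.} Put $\Lambda=2\Lambda_0+3$ and $\Theta=8^{\Lambda+2}$. Let $K_0\ge1$ be chosen below, and enlarge $\kappa_0$ so that $K(x,r_0/100)\ge K_0$. Let $[s,r_0]$ be the largest interval on which $N\le\Lambda$ and $K\ge K_0$. For $s\le r\le r_0/8$ we have $K(x,8r)\le\Theta K(x,r)$. Lemma~\ref{Minus} with $\vartheta=1/(2\Theta)$ gives
\[
\frac{m(x,r)}{K(x,r)^{4/5}}\le\frac12\,\frac{m(x,2r)}{K(x,2r)^{4/5}}+C .
\]
Hence $b\lesssim K^{-2/5}$ on $[s,r_0]$, with a constant independent of $K_0$. Since $r\partial_r\log K\ge\frac12$, we obtain $\int_s^{r_0}b\,dt/t\lesssim K_0^{-2/5}$. For large $K_0$, \eqref{Int} shows that $N(x,s)<\Lambda$. Therefore $s=\ell(x)$.

Finally, $-r\partial_rK^{-2/5}\ge\frac15K^{-2/5}$, so \eqref{Monot} follows from Proposition~\ref{Deriv}.
\end{proof}

From now on $\kappa\ge\kappa_0$. The function $\ell$ is continuous and positive. The bound $N\le\Lambda$ is a doubling property of $H$ above the scale $\ell$. By inclusion of balls it implies the following comparison: if $r\ge\ell(x)$, $d(x,y)\le\Gamma r$ and $r/\Gamma\le s\le\Gamma r\le r_0/4$, then
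\begin{equation}\label{Comp}
K(y,s)\lesssim_\Gamma K(x,r)\lesssim_\Gamma K(y,s)+1 .
\end{equation}

\section{The curvature on regular balls}\label{SReg}

\begin{lem}\label{Core}
If $r\le r_0/100$ and $K(x,r)\le K'$, then $r^{2+j}|\nabla^jF|+r^{1+j}|\nabla^j\Psi|\le C(K')$ on $B_r(x)$ for $j\le2$.
\end{lem}

\begin{proof}
Replace $r$ by $\max(r,\ell(x))$ and rescale. By Proposition~\ref{Mono} and \eqref{Basic}, $\Psi$ and $F^+$ are bounded on $B_4$, and $F$ is bounded in $L^{5/3}(B_4)$. Interior estimates bound $F$ in $L^p$ for all $p<\infty$. In Coulomb gauge the connection is then bounded in $W^{1,p}$ and $\Psi$ in $W^{2,p}$. Bootstrapping in \eqref{SW2} gives the claim.
\end{proof}

Call $B_r(x)$ \emph{regular} if $N(x,r)+K(x,r)^{-2/5}+r^2\le\varepsilon_0$. The constant $\varepsilon_0$ is fixed by the next proposition.

\begin{prop}\label{Reg}
If $\varepsilon_0$ is small enough and $B_r(x)$ is regular, then on $B_{r/9}(x)$
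\[
|\Psi|^2\approx H(x,r),\qquad r|\nabla\Psi|\lesssim|\Psi|,\qquad r^2|F|\lesssim1 .
\]
Moreover, $r^2\int_{B_{r/10}(x)}|\nabla F|^2\lesssim K(x,r)^2$.
\end{prop}

\begin{proof}
Let $y\in\bar B_{r/4}(x)$ and put $h(t)=N(y,t)+b(y,t)+t^2$.

\step1{There is a constant $K_1\ge K_0$, independent of $\varepsilon_0$, such that $h(s)\lesssim\varepsilon_0$ for all $s\le r/4$ with $K(y,s)\ge K_1$.}

The point is to make the bound for $b$ homogeneous. We claim that, for $K=K(y,t)\ge K_1$,
\begin{equation}\label{Hom}
b(y,t)\lesssim K^{-1/15}h(4t).
\end{equation}
Write $h=h(4t)$. If $h\ge K^{-1/3}$, this follows from $b\lesssim K^{-2/5}$. Otherwise $h$ is small. Rescale to $t=1$. By \eqref{Energy}, $\int_{B_2}|\nabla\Psi|^2+|F|^2\lesssim hK^2$. By the Poincar\'e inequality, $|\Psi|\gtrsim K$ on $B_1$ outside a set of volume $O(h)$. That set contributes $O(Kh)$ to $\int|F|$. Also, \eqref{London} gives $\int_{B_1}|\Psi|^2|F|\lesssim K\sqrt h+K^2h$. Hence
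\[
\|F\|_{L^1(B_1)}\lesssim K\sqrt h\,\bigl(K^{-2}+\sqrt h\bigr).
\]
Since $m\le\|F\|_{L^1}^{1/5}\|F\|_{L^2}^{4/5}$, we obtain $b\lesssim h(K^{-4/5}+h^{1/5})$. This proves \eqref{Hom}.

By \eqref{Comp} and inclusion of balls, $N(y,r/4)\lesssim\varepsilon_0$, and $b(y,t)\lesssim\varepsilon_0$ for $t\in[r/16,r/4]$. Let $\bar h$ be the maximum of $h$ on $[s,r/4]$. Integrating the second formula of Proposition~\ref{Deriv} and using \eqref{Hom} gives $\bar h\lesssim\varepsilon_0+K_1^{-1/15}\bar h$. Choose $K_1$ large.

\step2{Put $w=|\nabla\Psi|^2+|F|^2$ and $u=w/|\Psi|^2$. If $\varepsilon_0$ is small, then $\Psi(y)\ne0$ and $u(y)\le\ell_1(y)^{-2}$, where $K(y,\ell_1(y))=K_1$.}

For small $\varepsilon_0$ we have $\ell_1(y)\le r/4$. Rescale $B_{\ell_1(y)}(y)$ to unit size. Lemma~\ref{Core} gives $C^2$ bounds independent of $\varepsilon_0$, while $N+b\lesssim\varepsilon_0$ by Step 1. So $\nabla\Psi$ and $F$ tend to zero uniformly as $\varepsilon_0\to0$. In particular $|\Psi|$ is nearly constant, and $|\Psi(y)|\gtrsim K_1$.

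\step3{We have $u\lesssim r^{-2}$ on $B_{r/8}(x)$.}

This is a point selection argument as in \cite{CS}. Commuting derivatives and using \eqref{Weitz} and \eqref{Max},
\[
\tfrac12\Delta|\nabla\Psi|^2=|\nabla^2\Psi|^2+\tfrac12|\nabla F^+|^2+4|J|^2+O\bigl((1+|F|)|\nabla\Psi|^2+|\Psi|^2\bigr).
\]
By \eqref{London0}, $\frac12\Delta|F|^2$ contains the positive term $4|\Psi|^2|F|^2$, which absorbs $|F||\nabla\Psi|^2$ at the cost of $|\nabla\Psi|^4/|\Psi|^2$. Thus
\[
\Delta w\gtrsim-(1+u)w-|\Psi|^2 .
\]

Let $y$ maximize $(r/4-d(x,y))^2u(y)$ on $\bar B_{r/4}(x)$, and suppose that the maximum is at least $4$. Put $s=u(y)^{-1/2}$. Then $u\le4s^{-2}$ on $B_s(y)$, so $|\Psi|\approx|\Psi(y)|$ and $\Delta w\gtrsim-s^{-4}|\Psi(y)|^2$ there. By Step 2, $s\ge\ell_1(y)$. Step 1 and \eqref{Energy} give $\int_{B_{s/2}(y)}w\lesssim\varepsilon_0s^2|\Psi(y)|^2$. The mean value inequality on $B_{\delta s}(y)$ yields
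\[
s^{-2}|\Psi(y)|^2=w(y)\lesssim(\varepsilon_0\delta^{-4}+\delta^2)\,s^{-2}|\Psi(y)|^2 .
\]
This is absurd if first $\delta$ and then $\varepsilon_0$ are chosen small.

\step4{Conclusion.}

Rescale to $r=1$. On $B_{1/8}$, Step 3 and doubling give $|\Psi|\approx K$ and $|\nabla\Psi|+|F|\lesssim K$. As $K$ is large, \eqref{London} becomes $cK^2|F|-\Delta|F|\lesssim K^2$ with $c>0$. For $y\in B_{1/9}$ compare $|F|$ on $B_{1/100}(y)$ with a large multiple of $1+Kd(y,\cdot)^2$. The maximum principle gives $|F(y)|\lesssim1$. Pairing \eqref{London0} with $F$ times the square of a cut-off function gives the bound for $\nabla F$.
\end{proof}

The next estimate is the quadratic gain mentioned in the introduction.

\begin{prop}\label{Quad}
Let $B_r(x)$ be regular. Let $v_0,v_1,v_2$ be vector fields on $B_{r/10}(x)$ with $|v_a|\le\Gamma r$ and $|v_0\wedge v_1\wedge v_2|\ge r^3/\Gamma$. Then for any real numbers $n_a$,
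\[
r^{-2}\!\int_{B_{r/20}(x)}|F|\lesssim_\Gamma K^{-1}+r^2+\frac1{r^4H}\sum_a\int_{B_{r/10}(x)}|\nabla_{v_a}\Psi-n_a\Psi|^2 .
\]
\end{prop}

\begin{proof}
Rescale to $r=1$. The algebra $\mathbb H=\R\oplus\gamma(\Lambda^+)$ acts on $S^+$ as the quaternions and commutes with $i$. Write
\[
\nabla_v\Psi=p(v)\Psi+P(v),\qquad p(v)\in\mathbb H,\quad P(v)\perp\mathbb H\Psi .
\]
By Proposition~\ref{Reg}, $|p|\lesssim1$. In an orthonormal frame the Dirac equation reads $\nabla_1\Psi=\sum_{j\ge2}\gamma_1\gamma_j\nabla_j\Psi$, and $\gamma_1\gamma_j\in\mathbb H$. So $P$ satisfies the same relation. Taking $e_1$ orthogonal to the $v_a$, we get
\[
|P|\lesssim_\Gamma\sum_a|P(v_a)|\le\sum_a|\nabla_{v_a}\Psi-n_a\Psi| .
\]

For $p,p'\in\mathbb H$ the definitions of $J$ and $q$ give
\[
|\la ip\Psi,\nabla\Psi\ra|\lesssim|p|(|J|+|\nabla q|),\qquad|\la ip\Psi,p'\Psi\ra|\lesssim|p||p'||q| .
\]
Recall that $4J=d^*F$ and $q=F^+$. Expanding $\la iP(v),P(w)\ra$ therefore shows that
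\[
|Q|\lesssim|P|^2+|\nabla F|+|F| .
\]
Integrate \eqref{London} against a cut-off function and use Proposition~\ref{Reg}. The result is $K^2\int_{B_{1/20}}|F|\lesssim\int_{B_{1/10}}|P|^2+K+r^2K^2$.
\end{proof}

Put $\lambda_0=\varepsilon_0/2$. There are constants $K_2\ge K_0$ and $r_1>0$ such that
\begin{equation}\label{Low}
r\le r_1,\quad K(x,r)\ge K_2,\quad\cN(x,r)\le\lambda_0\qquad\Longrightarrow\qquad B_r(x)\text{ is regular.}
\end{equation}

\section{A uniform bound for the curvature}\label{SBound}

In this section everything takes place in a normal coordinate ball of radius at most $r_1$. Take $r_1\le r_0/100$ so small that Riemannian and Euclidean distances there differ by a factor of at most $1.01$. Lines, planes and differences of points refer to these coordinates.

\subsection{The geometry of points with pinched frequency}

For $s\ge\ell(y)$ define the \emph{drop}
\[
\fd(y,s)=\cN(y,40s)-\cN(y,10s)\ge0 .
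\]
Integrate \eqref{Monot} over $[20s,40s]$ and choose a radius $t$ in this interval where the right hand side is at most its average. The field $\xi$ centred at $y$ equals $z-y+O(|z-y|^2)$. So with $n_y=N(y,t)$ we obtain
\begin{equation}\label{Drop}
s^2+K(y,s)^{-2/5}+|n_y-\cN(y,10s)|+\frac1{s^4H(y,s)}\int_{B_{8s}(y)}|\nabla_{z-y}\Psi-n_y\Psi|^2dz\lesssim\fd(y,s).
\end{equation}

We will use the following limiting procedure. Consider solutions with $\fd(y_k,s_k)\to0$. Rescale $B_{s_k}(y_k)$ to $B_1(0)$ and divide $\Psi_k$ by a constant so that $H=1$ there. By \eqref{Drop}, $s_k\to0$ and $K\to\infty$. On $B_8$ the spinors are bounded, and $\nabla\Psi_k$ is bounded in $L^2$. Along a subsequence the metrics converge to a constant one, $|\Psi_k|^2\to f$ in $L^1$ with $f\not\equiv0$ on $B_1$, and
\[
z\cdot\nabla f=2\nu f,\qquad\nu=\lim\cN(y_k,10s_k)\in[0,\Lambda].
\]
For a constant vector $v$, real numbers $c_k$, and a ball $U$ with $B_1\subset U\subset B_8$, we have
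\begin{equation}\label{Split}
\nabla_v\Psi_k-c_k\Psi_k\to0\ \text{ in }L^2(U)\qquad\Longrightarrow\qquad c_k\to0 .
\end{equation}
Indeed, the $c_k$ are bounded, and a limit point $c$ satisfies $\partial_vf=2cf$. Since $[\partial_v,z\cdot\nabla]=\partial_v$, this forces $cf=0$.

\begin{lem}\label{Plane}
There is $\eta_1\in(0,\lambda_0/2]$ with the following property. If $s\ge\ell(y)$, $\cN(y,s)\ge\lambda_0/2$ and $\fd(y,s)\le\eta_1$, then there is a two-plane $V$ through $y$ such that
\[
\dist(y',V)^2\lesssim s^2\bigl(\fd(y,s)+\fd(y',s)\bigr)
\]
for all $y'\in B_{3s}(y)$ with $s\ge\ell(y')$.
\end{lem}

\begin{proof}
Consider the quadratic form on $\R^4$ given by
\[
\mathcal Q(v)=\frac1{s^4H(y,s)}\min_{c\in\R}\int_{B_{5s}(y)}|s\nabla_v\Psi-c\Psi|^2 .
\]
Subtracting \eqref{Drop} at $y$ and at $y'$ gives $\mathcal Q((y'-y)/s)\lesssim\fd(y,s)+\fd(y',s)$. It suffices to bound the second largest eigenvalue of $\mathcal Q$ from below, for then $V$ may be taken parallel to the eigenvectors of the two smallest eigenvalues.

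If no such bound holds for any $\eta_1$, apply the limiting procedure. By \eqref{Split}, $\nabla_v\Psi_k\to0$ for three independent vectors $v$. The Dirac equation gives the same for all $v$. Then $f$ is constant on $B_5$, contradicting $\nu\ge\lambda_0/2$.
\end{proof}

For a measure $\sigma$ on $\R^4$ put
\[
\beta(z,s)^2=s^{-4}\inf_V\int_{B_s(z)}\dist(\cdot,V)^2d\sigma,
\]
where $V$ runs over affine two-planes and the balls are Euclidean. I use the discrete Reifenberg theorem of Naber and Valtorta \cite[Thm~3.4]{NV} in the following form.

\begin{thm}[Mi\'skiewicz {\cite[Thm~1.1]{Mi}}]\label{Reif}
Let $B_{r_j}(x_j)$ be disjoint balls in $B_2\subset\R^4$ and $\sigma=\sum r_j^2\delta_{x_j}$. Suppose that
\[
\int_{B_t(w)}\int_0^t\beta(z,s)^2\,\frac{ds}s\,d\sigma(z)\le\mathcal Jt^2
\]
for every ball $B_t(w)\subset B_2$. Then $\sigma(B_1)\le C(1+\sqrt{\mathcal J})$ with an absolute constant $C$.
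\end{thm}

Call a finite family of pairs $(x_j,r_j)$ \emph{separated} if $d(x_i,x_j)\ge\frac12\max(r_i,r_j)$ for $i\ne j$.

\begin{lem}\label{Pack}
After decreasing $\eta_1$ the following holds. Let $(x_j,r_j)$ be separated, with $x_j\in B_r(x)$ and $\ell(x_j)\le r_j\le r$. Suppose that $\cN(x_j,r_j)\ge\lambda_0/2$ and $\cN(x_j,800r)-\cN(x_j,r_j)\le\eta_1$ for all $j$. Then $\sum r_j^2\lesssim r^2$.
\end{lem}

\begin{proof}
Let $\sigma=\sum r_j^2\delta_{x_j}$. In this proof balls are Euclidean. Call a ball \emph{occupied} if it contains at least two atoms. Every atom $x_j$ in an occupied ball of radius $t$ has $r_j\le5t$. Let $\Pi<\infty$ be the supremum of $\sigma(B_t(w))/t^2$ over occupied balls; we may assume that there are some. Only $t\le2r$ matters for this supremum.

If $B_s(z)$ is not occupied, then $\beta(z,s)=0$. If it is occupied and $s\le4r$, apply Lemma~\ref{Plane} at scale $5s$ to an atom of $B_s(z)$ with least drop. This gives
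\[
\beta(z,s)^2\lesssim s^{-2}\sum_{x_j\in B_s(z)}r_j^2\,\fd(x_j,5s).
\]
For a given $x_j$, the points $z\in B_s(x_j)$ with $B_s(z)$ occupied have $\sigma$-measure at most $4\Pi s^2$. Moreover, $\int_{r_j/5}^{4r}\fd(x_j,5s)\,ds/s\lesssim\eta_1$ by monotonicity. So for $t\le4r$ the double integral in Theorem~\ref{Reif} is $O(\eta_1\Pi^2t^2)$.

Apply that theorem, rescaled, to the disjoint balls $B_{r_j/5}(x_j)$ whose centres lie in a given occupied ball. We get $\Pi\lesssim1+\sqrt{\eta_1}\,\Pi$. Hence $\Pi\lesssim1$ if $\eta_1$ is small.
\end{proof}

Lemma~\ref{Pack} extends, with a larger constant, to \emph{almost separated} families. By this I mean that the radii are dyadic multiples of one number, that each ball $B_{r_j}(x_j)$ contains boundedly many centres with the same radius, and that the separation condition holds whenever $r_i/r_j$ exceeds some fixed constant. Such a family splits into boundedly many separated ones.

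\begin{lem}\label{Cone}
There are $\gamma_1\in(0,1)$ and $\gamma_2\in(0,\gamma_1/2)$ such that for every $\rho>0$ there is $\eta>0$ with the following property. Let $y_0,y_1,y_2\in B_{2s}(y)$ satisfy
\[
s\ge\ell(y_a),\qquad\fd(y_a,s)\le\eta,\qquad|(y_1-y_0)\wedge(y_2-y_0)|\ge\tfrac12\rho^2s^2 .
\]
Let $V$ be the plane through these points, and let $z\in B_{3s}(y)$.
\begin{enumerate}[(i)]
\item If $\dist(z,V)\le\gamma_1s$, then $s\ge\ell(z)$ and $\cN(z,s)\ge\cN(y_0,10s)-\eta_1/2$.
\item If $\dist(z,V)\ge\gamma_1s$, then $B_{\gamma_2s}(z)$ is regular, $\gamma_2s\ge\ell(z)$, and $\cN(z,\gamma_2s)<\lambda_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\rho$, let $\eta\to0$, and apply the limiting procedure at $y_0$. Let $U$ be the limit of the balls $B_{5s}(y)$. By \eqref{Drop} and \eqref{Split}, $\nabla_v\Psi_k\to0$ in $L^2(U)$ for $v$ parallel to the limit plane $V$. Let $(\varrho,\phi)$ be polar coordinates normal to $V$. Then $\nabla_{\varrho\partial_\varrho}\Psi_k-\nu\Psi_k\to0$, and the Dirac equation gives
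\begin{equation}\label{Ang}
\nabla_{\partial_\phi}\Psi_k-\nu\,\mathsf I\,\Psi_k\to0\quad\text{in }L^2(U),\qquad\mathsf I=\gamma(e_\phi)\gamma(e_\varrho).
\end{equation}
The endomorphism $\mathsf I$ is constant and skew-adjoint. Hence $\partial_\phi f=0$, and $f$ is a positive multiple of $\varrho^{2\nu}$.

Both $H$ and $\partial_tH$ are integrals of $|\Psi_k|^2$ against bounded weights. By Proposition~\ref{Deriv}, $N_k(z,t)$ therefore converges to the value of $\frac12t\partial_t\log H$ computed from $f$, and $K_k(z,t)\to\infty$. Both limits are uniform in $z$ and in $t\in[\gamma_2,1]$, for any fixed $\gamma_2>0$. The limit of $N_k$ is a continuous function of $\nu$ and $\varrho(z)/t$. It equals $\nu$ when $\varrho(z)=0$, and it tends to zero as $\varrho(z)/t\to\infty$, uniformly in $\nu\in[0,\Lambda]$. Choose $\gamma_1$ and then $\gamma_2$ accordingly.
\end{proof}

\subsection{An upper bound for the total curvature}

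The size of the set of high frequency can be estimated along with the curvature. Fix $t\le r_1$ and put
\[
\Sigma_t=\{z\mid t\ge\ell(z),\ \cN(z,t)>\lambda_0\},\qquad\varsigma=\bigl(|F|+t^{-2}\mathbf 1_{\Sigma_t}\bigr)\vol .
\]

\begin{prop}\label{Measure}
We have $\varsigma(B_r(x))\lesssim r^2$ for all $x$ and $r$, uniformly in $t$.
\end{prop}

\begin{proof}
Define
\[
\cN^*(x,r)=\max\{\cN(y,s)\mid s\ge\ell(y),\ d(x,y)+s\le r\},
\]
with $\max\varnothing=-\infty$. Then $\cN^*(x',r')\le\cN^*(x,r)$ whenever $d(x,x')+r'\le r$. Let
\[
M(\lambda)=\sup\{r^{-2}\varsigma(B_r(x))\mid10^4r\le r_1,\ \cN^*(x,10^4r)\le\lambda\}.
\]
We will show that $M(\lambda_0)\lesssim1$, and that there is a constant $\eta>0$ with
\begin{equation}\label{Ind}
M(\lambda)\lesssim1+M(\lambda-\eta)\qquad\text{for all }\lambda\ge\lambda_0 .
\end{equation}
Since $M$ is nondecreasing and $\cN\le\Lambda+C_1r_0^2$, a bounded number of iterations then proves the proposition for $10^4r\le r_1$. Larger balls are handled by covering.

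\step1{The bound $M(\lambda_0)\lesssim1$.}

If $K(x,10^4r)\le K_2$, then $|F|\lesssim r^{-2}$ on $B_r(x)$ by Lemma~\ref{Core}. Otherwise the same holds by \eqref{Low} and Proposition~\ref{Reg}. If $t\le r$, then $\Sigma_t$ misses $B_r(x)$. If $t>r$, it contributes $O(r^4/t^2)=O(r^2)$.

\step2{A covering.}

Fix $\lambda\ge\lambda_0$ and a ball $B_r(x)$ as in the definition of $M(\lambda)$. A small dyadic number $\rho$ is fixed in Step 3, and then $\eta\le\eta_1/2$ is given by Lemma~\ref{Cone}. Let $s$ range over the numbers $2^{-j}r$ with $j\ge0$. Put
\[
G_s=\{y\in B_{2r}(x)\mid s\ge\ell(y),\ \cN(y,s)>\lambda-\eta\}.
\]
These sets decrease as $s$ decreases and are eventually empty. Choose a maximal $s$-separated subset $Y_s\subset G_s$. Let $\mathcal P$ be the finite set of pairs $(y,s)$ with $y\in Y_s$, and put
\[
\cA(y,s)=\{z\in B_r(x)\cap B_{3s}(y)\mid d(z,G_{s/2})\ge s\}.
\]
A point $z\in B_r(x)$ either satisfies $d(z,G_r)\ge2r$ or lies in some $\cA(y,s)$: take the least $s$ with $d(z,G_s)<2s$.

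If $z\in B_r(x)$ and $d(z,G_s)\ge2s$, then $\cN^*(z,s)\le\lambda-\eta$. Covering by small balls centred at such points, we find that the points with $d(z,G_r)\ge2r$ have $\varsigma$-measure $O(M(\lambda-\eta)r^2)$, and that
\begin{equation}\label{Crude}
\varsigma(\cA(y,s))\lesssim M(\lambda-\eta)\,s^2 .
\end{equation}
Since $\cN^*(x,10^4r)\le\lambda$, Lemma~\ref{Pack} applies to every almost separated family of pairs $(z,s)$ with $z\in B_{4r}(x)$, $\ell(z)\le s\le r$ and $\cN(z,s)\ge\lambda-\eta_1$. In particular,
\begin{equation}\label{Scale}
\#Y_s\cdot s^2\lesssim r^2 .
\end{equation}

We split $\mathcal P$ into three classes. For the first two we show $\sum s^2\lesssim r^2$ and use \eqref{Crude}. For the third this sum may be large, and Proposition~\ref{Quad} is needed.

\step3{Thin pairs.}

Call $(y,s)\in\mathcal P$ \emph{thin} if $G_{\rho^3s}\cap\bar B_s(y)$ lies within distance $\rho s$ of a line. Let $\Xi<\infty$ be the supremum, over all $w$ and $s$, of
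\[
s^{-2}\sum\{s'^2\mid(y',s')\text{ thin},\ s'\le s,\ d(w,y')\le s\}.
\]
Go through the pairs in such a sum in order of decreasing radius. Keep a pair if its centre lies outside $\bar B_{s_i}(y_i)$ for every pair $(y_i,s_i)$ already kept. The kept pairs are separated, so $\sum s_i^2\lesssim s^2$ with a constant independent of $\rho$.

Every pair $(y',s')$ in the sum satisfies $s'\le s_i$ and $y'\in\bar B_{s_i}(y_i)$ for some $i$. Those with $s'>\rho^3s_i$ contribute at most $C(\rho)s_i^2$. The others have $y'\in G_{\rho^3s_i}$, so their centres lie in $O(1/\rho)$ balls of radius $\rho s_i$. They contribute $O(\rho\,\Xi s_i^2)$. Thus $\Xi\le C(\rho)+C\rho\,\Xi$. Fix $\rho$ so small that $C\rho\le\frac12$. Then $\sum_{\rm thin}s^2\lesssim r^2$.

\step4{Pairs whose plane meets the region.}

If $(y,s)$ is not thin, there are points $x_0,x_1,x_2\in G_{\rho^3s}\cap\bar B_s(y)$ with $|(x_1-x_0)\wedge(x_2-x_0)|\ge\rho^2s^2$. Let $y_a$ be the centre of a pair at which the maximum $\cN^*(x_a,\rho^3s)$ is attained. Then $d(x_a,y_a)\le\rho^3s$, $\cN(y_a,10s)>\lambda-\eta$, and
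\begin{equation}\label{Star}
\fd(y_a,s)\le\cN^*(x_a,41s)-\cN^*(x_a,\rho^3s)\le\eta .
\end{equation}
As $\rho$ is small, Lemma~\ref{Cone} applies to $y_0,y_1,y_2$. Let $V$ be their plane.

The second class consists of the pairs for which some $z\in\cA(y,s)$ has $\dist(z,V)\le\gamma_1s$. Choose one such $z$ for each pair. Then $\cN(z,s)\ge\lambda-\eta_1$. Let $(z,s)$ and $(z',s')$ arise in this way, with $s'\le s/8$. The point $z'$ is within $3s'$ of $G_{s'}\subset G_{s/2}$, whereas $d(z,G_{s/2})\ge s$. Hence $d(z,z')\ge s/2$. So these pairs are almost separated, and $\sum s^2\lesssim r^2$ for the second class.

\step5{The remaining pairs.}

Now every $z\in\cA(y,s)$ is at distance at least $\gamma_1s$ from $V$, so $B_{\gamma_2s}(z)$ is regular. On this ball the vector fields $v_a(w)=w-y_a$ satisfy $|v_0\wedge v_1\wedge v_2|\gtrsim s^3$. Cover $\cA(y,s)$ by boundedly many balls $B_{\gamma_2s/20}(z)$. Proposition~\ref{Quad}, \eqref{Drop} and \eqref{Comp} give
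\begin{equation}\label{Fine}
\int_{\cA(y,s)}|F|\lesssim s^2\sum_a\fd(y_a,s).
\end{equation}

To sum these terms, fix $a$ and a level $\lambda'\in(\lambda-\eta,\lambda)$. Let $\mathcal P_{\lambda'}$ consist of the pairs of the third class with
\[
\cN^*(x_a,\rho^3s)\le\lambda'<\cN^*(x_a,41s).
\]
Take two of them, with data $(x_a,s)$ and $(x_a',s')$ and with $82s'\le\rho^3s$. Then $d(x_a,x_a')\ge\rho^3s/2$, since otherwise
\[
\lambda'<\cN^*(x_a',41s')\le\cN^*(x_a,\rho^3s)\le\lambda' .
\]
So the pairs $(x_a,\rho^3s)$ are almost separated, and Lemma~\ref{Pack} gives $\sum_{\mathcal P_{\lambda'}}s^2\lesssim r^2$. By \eqref{Star},
\[
\sum s^2\,\fd(y_a,s)\le\int_{\lambda-\eta}^\lambda\ \sum_{\mathcal P_{\lambda'}}s^2\ d\lambda'\lesssim r^2 .
\]
Together with \eqref{Fine}, this bounds the curvature in the third class.

It remains to treat $\Sigma_t$. If $t\le\gamma_2s$, then $\Sigma_t$ misses $\cA(y,s)$, by Lemma~\ref{Cone}\,(ii) and monotonicity. By \eqref{Scale} the other pairs contribute $O\bigl(\sum_{s<t/\gamma_2}r^2s^2/t^2\bigr)=O(r^2)$. This proves \eqref{Ind}.
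\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{Bound}}]
For $\kappa\ge\kappa_0$ the estimate is contained in Proposition~\ref{Measure}. For $\kappa\le\kappa_0$, \eqref{Basic} and Lemma~\ref{Minus} bound $\Psi$ in $L^\infty$ and $F$ in $L^{5/3}$. Then $F$ is uniformly bounded, as in Lemma~\ref{Core}.

The $L^1$ bound confines $c_1(L)$ to a bounded subset of $H^2(X;\R)$. Only finitely many $\Spinc$ structures have this property.
\end{proof}

\section{The structure of the blow-up set}\label{SLimit}

\begin{proof}[\textbf{Proof of Theorem~\ref{Main}}]
By Theorem~\ref{Bound} we may assume that the $\Spinc$ structure is fixed. Here $\Psi_k$ is normalized as in \eqref{SW}, whereas $H_k,K_k,N_k,\ldots$ refer to the solution $\kappa_k\Psi_k$ of \eqref{SW2}.

\step1{Convergence.}

Choose gauges in which $A_k=A_0+\alpha_k$, where $d^*\alpha_k=0$ and the harmonic parts are bounded. The kernel that recovers $\alpha_k$ from $d\alpha_k$ is $O(d(x,y)^{-3})$. So $\alpha_k$ is bounded in $L^{5/4}$ by Theorem~\ref{Bound}.

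Pass to a subsequence along which $|\Psi_k|^2$, $\kappa_k^{-2}e_k$ and $F_k$ converge weakly as measures. By Proposition~\ref{Mono}, $\ell_k\to0$ uniformly, and $H_k(x,r)\gtrsim_r\kappa_k^2$ for fixed $r$ and large $k$. Hence $\kappa_k^{-2}H_k$ and $\cN_k$ converge pointwise to continuous functions $H_\infty>0$ and $\cN_\infty$, and $\cN_\infty$ is nondecreasing in $r$. Put
\[
\nu(x)=\lim_{r\to0}\cN_\infty(x,r),\qquad Z=\{\nu\ge\lambda_0\}.
\]
The function $\nu$ is upper semicontinuous, so $Z$ is closed. By Proposition~\ref{Deriv}, $H_\infty(x,r)=r^{2\nu(x)+o(1)}$, so $\nu$ is the vanishing order.

If $x\notin Z$, then by \eqref{Low} some fixed ball about $x$ is regular for all large $k$. Near $x$ the curvatures are then bounded, and $|\Psi_k|$ is bounded away from zero. Elliptic estimates bound $\alpha_k$ in $W^{1,p}_{\rm loc}(X\setminus Z)$ and $\Psi_k$ in $W^{2,p}_{\rm loc}(X\setminus Z)$ for all $p<\infty$. A subsequence converges in $C^0_{\rm loc}\times C^1_{\rm loc}$ to a pair $(A,\Psi)$ with $\Psi$ nowhere zero, $\slD\Psi=0$ and $\mu(\Psi)=0$.

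If $x\in Z$, then \eqref{Basic} gives $\limsup_k\sup_{B_r(x)}|\Psi_k|^2\lesssim r^{2\lambda_0}$. So $|\Psi_k|$ converges uniformly on $X$ to a continuous function with zero locus $Z$.

\step2{Proof of (i).}

Let $t\le r_1$ and $d(z,Z)<t/9$. By \eqref{Low} and Proposition~\ref{Reg}, $z$ lies in the set $\Sigma_t$ of the $k$-th solution for all large $k$. Proposition~\ref{Measure} and Fatou's lemma give
\[
\vol\bigl(\{z\in B_r(x)\mid d(z,Z)<t/9\}\bigr)\lesssim t^2r^2 .
\]
This proves the volume bound and shows that $\cH^2(Z\cap B_r(x))\lesssim r^2$.

By Egorov's theorem, up to a null set $Z$ is a countable union of compact sets $Z'$, each in one coordinate ball, on which $\cN_\infty(\cdot,r)\to\nu$ uniformly. The limiting drop $\fd_\infty(\cdot,s)$ tends to zero uniformly on $Z'$. For each small $s$ the conclusion of Lemma~\ref{Plane} passes to the limit $k\to\infty$, since the planes subconverge. With $\sigma=\cH^2|_{Z'}$ we get, as in Lemma~\ref{Pack},
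\[
\beta(z,s)^2\lesssim s^{-2}\int_{B_s(z)}\fd_\infty(y,s)\,d\sigma(y).
\]
Since $\sigma(B_s)\lesssim s^2$ and $\int_0\fd_\infty(y,s)\,ds/s\lesssim1$, the function $\int_0^1\beta(z,s)^2ds/s$ is finite for $\sigma$-almost every $z$. By a theorem of Azzam and Tolsa \cite{AT}, a set of finite $\cH^2$ measure with this property is $2$-rectifiable.

\step3{The singular part of the limiting curvature.}

Let $\Omega$ be the weak limit of $F_k$. It is closed and satisfies $|\Omega|(B_r(x))\lesssim r^2$. Away from the Lebesgue null set $Z$ it equals $\frac i2(F_A-\omega_1)$, so $F_A$ is integrable. On $Z$ we have $|\Omega|\lesssim\cH^2$, so $\Omega|_Z=\Omega_Z\,\cH^2|_Z$ for a bounded Borel two-form $\Omega_Z$. Put $T=\pi^{-1}\Omega|_Z$. The convergence asserted in (ii) holds, and it remains to identify $T$.

Almost every $z\in Z$ has the following properties. It lies in one of the sets $Z'$, and $Z$ and $Z'$ have the same approximate tangent plane $V$ at $z$. It is a Lebesgue point of $\Omega_Z$. The measure $|\Omega|$ restricted to $X\setminus Z$ has two-dimensional density zero at $z$.

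At such a point the rescalings of $\Omega$ converge to $\Omega_Z(z)\,\cH^2|_V$. This form is closed, so the exterior product of $\Omega_Z(z)$ with each normal covector of $V$ vanishes. Therefore $\Omega_Z(z)=c\,n_1\wedge n_2$, where $n_1,n_2$ is an orthonormal basis of the conormal plane. Thus $T$ is the rectifiable current with multiplicity $\theta=|c|/\pi\lesssim1$, oriented according to the sign of $c$.

\step4{Integrality and parity.}

Let $s_j\to0$. Since $V$ is tangent to $Z'$, there are points $y_{0,j},y_{1,j},y_{2,j}\in Z'$ such that $(y_{a,j}-z)/s_j$ converge to $0$ and to an orthonormal basis of $V$. Choose $k_j\to\infty$ so fast that
\[
\fd_{k_j}(y_{a,j},s_j)\to0,\qquad\cN_{k_j}(y_{0,j},10s_j)\to\nu(z),
\]
and the curvatures $F_{k_j}$, rescaled by $s_j$ about $z$, converge weakly to $c\,n_1\wedge n_2\,\cH^2|_V$. This is the situation in the proof of Lemma~\ref{Cone}, with $\nu=\nu(z)$. In particular, each point of $B_3\setminus V$ is the centre of a ball which is regular for all large $j$.

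In suitable trivializations over the whole of $B_3$, the rescaled connections are $d-ia_j+o(1)$. Here $da_j$ is the rescaled curvature, $d^*a_j=0$, and $a_j$ is bounded in $L^{5/4}$ by Theorem~\ref{Bound}. A subsequence of $a_j$ converges weakly to a form $a$ with $da=c\,n_1\wedge n_2\,\cH^2|_V$. Away from $V$ the form $a$ is closed and smooth, and its period around $V$ is $c$.

By Proposition~\ref{Reg}, away from $V$ the convergence of $a_j$ is locally uniform, and the normalized spinors subconverge in $C^1_{\rm loc}$ to a nowhere vanishing $\Psi_*$. It satisfies $q(\Psi_*)=0$ and, by \eqref{Ang},
\[
\bigl(\partial_\phi-ia(\partial_\phi)\bigr)\Psi_*=\nu\,\mathsf I\,\Psi_* .
\]
Decompose $\Psi_*=\Psi_++\Psi_-$ according to the eigenvalues $\pm i$ of $\mathsf I$. The equation $q(\Psi_*)=0$ implies $|\Psi_+|=|\Psi_-|$, so neither component vanishes. Going once around $V$ multiplies $\Psi_\pm$ by $\exp(ic\pm2\pi i\nu)$. Both components are single-valued, so
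\[
c+2\pi\nu\in2\pi\Z\qquad\text{and}\qquad c-2\pi\nu\in2\pi\Z .
\]
Hence $2\nu\in\Z$ and $c/\pi\in2\nu+2\Z$. This completes the proofs of (ii) and (iii).

\step5{Proof of (iv).}

For $n=2$ the equation $\mu(\Psi)=0$ says that $\Psi$ is a positive multiple of a unitary map. Thus $s_0=\det\Psi/|\det\Psi|$ is a unit section of $L$ over $X\setminus Z$. Dividing $d^*F_k=4J_k$ by $\kappa_k^2$ shows that $\la\nabla\Psi,i\Psi\ra=0$. Equivalently, $\operatorname{Im}\operatorname{tr}(\Psi^{-1}\nabla\Psi)=0$, which means that $s_0$ is parallel. So $F_A=0$, and $T=\lim\frac i{2\pi}F_{A_k}$ is a cycle.

By Step 1, $\alpha_k\to\alpha=A-A_0$ in $L^1(X)$. Hence $F_{A_0}+d\alpha=-2\pi iT$ as currents. Let $s_1$ be a smooth section of $L$ transverse to zero, with oriented zero locus $Z_1$. Put $\hat s=s_1/|s_1|$ and write $\nabla^{A_0}\hat s=\hat\alpha\hat s$. Then $\hat\alpha\in L^1$ and $d\hat\alpha=F_{A_0}+2\pi i[Z_1]$.

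The map $u=s_0/\hat s$ to $S^1$ satisfies $u^{-1}du=-\alpha-\hat\alpha$ outside the closed $\cH^3$-null set $Z\cup Z_1$. Therefore $u\in W^{1,1}(X;S^1)$ and
\[
\tfrac1{2\pi i}\,d(u^{-1}du)=T-[Z_1].
\]
For any $W^{1,1}$ map to $S^1$ the left hand side is, up to sign, the boundary of the integer multiplicity rectifiable current carried by almost any level set \cite[Thm~3.8]{ABO}. The homology of integral currents is singular homology \cite{FF}. So $[T]=[Z_1]=\PD(c_1(L))$ in $H_2(X;\Z)$.
\end{proof}

The first corollary extends to dimension four the lower bound of \cite{H} for the measure of $Z$.

\begin{cor}
In case (iv) of Theorem~\ref{Main}, if $c_1(L)\ne0$, then $C^{-1}\le\cH^2(Z)\le C$. If $X$ is not spin, then the points of $Z$ with non-integral vanishing order form a set of positive $\cH^2$ measure.
\end{cor}

\begin{proof}
Integral cycles of small mass are boundaries \cite{FF}, and the mass of $T$ is at most $C\cH^2(Z)$. If $\nu$ is an integer almost everywhere, then $T/2$ is an integral cycle by (iii). Then $c_1(L)$ is even and $X$ is spin.
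\end{proof}

\begin{cor}\label{Three}
Theorems~\ref{Main} and~\ref{Bound} hold on a closed oriented three-manifold $M$, with one-dimensional currents and measures, and with the bound $\int_{B_r(x)}|F_A|\le Cr$.
\end{cor}

\begin{proof}
Pull the solutions back to $M\times S^1$. Up to constant rescalings of $\Psi$ and $\tau$ they solve \eqref{SW}. The blow-up set and the limiting current are $S^1$-invariant, and the curvatures have no component along $S^1$. So both are products with $S^1$, and slicing gives the assertions on $M$. For (iv), note that the cross product $H_1(M;\Z)\to H_2(M\times S^1;\Z)$ is injective.
\end{proof}

\section{Concluding remarks}

For two spinors, Corollary~\ref{Three} gives the current conjectured in \cite{H} for every blow-up set that arises from a sequence of monopoles. The definition in \cite{H} also admits solutions with $\tau=0$ that are not known to be limits. There is no sequence of curvatures in that case, and the present paper makes no claim about such sets.

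For $n\ge3$ only the sum $\frac i{2\pi}F_A+T$ is shown to be closed. I do not know whether $T$ itself can have a boundary.

Finally, Theorem~\ref{Main} bounds the multiplicity and determines its parity, but it does not give the bound that one expects to be optimal. In Step 4 of its proof, the integers $\nu\pm c/2\pi$ are the winding numbers of $\Psi_+$ and $\overline{\Psi}_-$ around $V$. For solutions invariant along $V$ these components are holomorphic, so both numbers are non-negative. This gives the inequality found by Doan \cite[Rem.~2.4]{D} on a surface times a circle. The arguments above give approximate invariance along $V$ only at scales where the frequency is pinched, and I have not been able to prove the following.

\begin{conj}
In the setting of Theorem~\ref{Main}, $\theta\le2\nu$ at $\cH^2$-almost every point of $Z$.
\end{conj}

\begin{thebibliography}{DMSV}
\small
\bibitem[ABO]{ABO} G.~Alberti, S.~Baldo, and G.~Orlandi, \emph{Functions with prescribed singularities}, J. Eur. Math. Soc. 5 (2003).
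\bibitem[AT]{AT} J.~Azzam and X.~Tolsa, \emph{Characterization of $n$-rectifiability in terms of Jones' square function: Part II}, Geom. Funct. Anal. 25 (2015).
\bibitem[Ba]{Ba} C.~B\"ar, \emph{On nodal sets for Dirac and Laplace operators}, Comm. Math. Phys. 188 (1997).
\bibitem[CS]{CS} Y.~Chen and M.~Struwe, \emph{Existence and partial regularity results for the heat flow for harmonic maps}, Math. Z. 201 (1989).
\bibitem[DMSV]{DMSV} C.~De Lellis, A.~Marchese, E.~Spadaro, and D.~Valtorta, \emph{Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps}, Comment. Math. Helv. 93 (2018).
\bibitem[D]{D} A.~Doan, \emph{Adiabatic limits and Kazdan--Warner equations}, arXiv:1701.07931.
\bibitem[FF]{FF} H.~Federer and W.~Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960).
\bibitem[H]{H} A.~Haydys, \emph{The infinitesimal multiplicities and orientations of the blow-up set of the Seiberg--Witten equation with multiple spinors}, arXiv:1607.01763.
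\bibitem[HW]{HW} A.~Haydys and T.~Walpuski, \emph{A compactness theorem for the Seiberg--Witten equation with multiple spinors in dimension three}, Geom. Funct. Anal. 25 (2015).
\bibitem[K]{K} I.~Kukavica, \emph{Quantitative, uniqueness, and vortex degree estimates for solutions of the Ginzburg--Landau equation}, Electron. J. Differential Equations (2000).
\bibitem[Mi]{Mi} M.~Mi\'skiewicz, \emph{Discrete Reifenberg-type theorem}, Ann. Acad. Sci. Fenn. Math. 43 (2018), arXiv:1612.02461.
\bibitem[NV1]{NV} A.~Naber and D.~Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017).
\bibitem[NV2]{NVYM} A.~Naber and D.~Valtorta, \emph{Energy identity for stationary Yang Mills}, Invent. Math. 216 (2019).
\bibitem[NT]{NT} M.~L.~Nguyen and O.~Thakar, \emph{Vector bundles on spin K\"ahler surfaces and the multi-spinor Seiberg--Witten equations}, arXiv:2611.17647.
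\bibitem[P]{P} G.~Parker, \emph{Concentrating Dirac operators and generalized Seiberg--Witten equations}, arXiv:2307.00694.
\bibitem[T14]{T14} C.~H.~Taubes, \emph{The zero loci of $\Z/2$ harmonic spinors in dimension 2, 3 and 4}, arXiv:1407.6206.
\bibitem[T16]{T16} C.~H.~Taubes, \emph{On the behavior of sequences of solutions to $\mathrm U(1)$ Seiberg--Witten systems in dimension 4}, arXiv:1610.07163.
\bibitem[Th]{Th} O.~Thakar, \emph{Compact multi-monopole moduli spaces on K\"ahler surfaces}, arXiv:2609.38595.
\bibitem[Zh]{Zh} B.~Zhang, \emph{Rectifiability and Minkowski bounds for the zero loci of $\Z/2$ harmonic spinors in dimension 4}, arXiv:1712.06254.
\end{thebibliography}

\end{document}
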